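\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{Cycle factors of optimal girth in pseudorandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is a constant $C$ such that every $(n,d,\lambda)$-graph with $d/\lambda\ge C$ contains every $2$-regular graph on $n$ vertices whose cycles have length at least $C\log n/\log(d/\lambda)$. This length is best possible up to the value of $C$. More generally, such a graph contains every $n$-vertex subdivision of maximum degree at most $d/5$ whose subdividing paths are this long, and it contains spanning linking systems of optimal depth. Results of this strength were known only for random graphs. The proof combines good embeddings in expanders with a procedure that halves the number of paths in a path cover, and with a product theorem for alternating groups.
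\end{abstract}

\section{Introduction}

A basic question about sparse expanders is which spanning subgraphs they share with random graphs. An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose non-trivial eigenvalues have absolute value at most $\lambda$. In 2003, Krivelevich and Sudakov~\cite{KS} conjectured that such a graph is Hamiltonian once $d/\lambda$ exceeds an absolute constant. This was proved two decades later by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS}.

In this paper we ask which other cycle factors are forced by the same hypothesis. For random graphs the answer is known up to a constant factor. Kahn, Lubetzky and Wormald~\cite{KLW} showed that a random cubic graph typically has a $C_\ell$-factor when $\ell\mid n$ and $\ell$ is a large enough multiple of $\log n$. Very recently, Cohen Antonir, Lichev and Zhukovskii~\cite{CLZ} proved, for $C\log n/n\le p=n^{-1+o(1)}$, that $G(n,p)$ typically contains all cycle factors of girth at least $C\log n/\log(np)$. Both proofs rely on the randomness of the host graph.

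Much less was known for $(n,d,\lambda)$-graphs. Han, Kohayakawa, Morris and Person~\cite{HKMP} found every cycle factor when $\lambda=O(d^2/(n\log n))$, which forces the graph to be fairly dense. In sparse graphs the main tool for controlling path lengths is a \emph{linking system}: a graph with two lists of terminals in which every bijection between the lists is realised by disjoint paths, of a common length called the \emph{depth}, that cover all vertices. Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP} built linking systems of depth $O(\log^3n)$ from sorting networks, and used them to embed spanning trees when $d/\lambda\ge C\log^3n$. As pointed out in~\cite[Section~1.3]{CLZ}, sorting networks cannot give depth $o(\log n)$, and the known combinatorial techniques do not reach the optimal depth even in $G(n,p)$.

Our first theorem gives the optimal girth for all spectral ratios above an absolute constant.

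\begin{theorem}\label{thm:cycles}
There exists $C>0$ such that every $(n,d,\lambda)$-graph with $d/\lambda\ge C$ contains every $2$-regular graph on $n$ vertices whose cycles all have length at least
\[C\,\frac{\log n}{\log(d/\lambda)}.\]
\end{theorem}

The bound is sharp up to the value of $C$. Indeed, the non-bipartite Ramanujan graphs of Lubotzky, Phillips and Sarnak~\cite{LPS} have $\lambda\le2\sqrt{d-1}$ and girth at least $\frac23\log_{d-1}n$. For large $d$ they therefore have no cycle at all of length less than $\frac29\log n/\log(d/\lambda)$.

We deduce Theorem~\ref{thm:cycles} from a result on subdivisions, in which the maximum degree is also of optimal order.

\begin{theorem}\label{thm:subdiv}
There exists $C>0$ such that the following holds for every $(n,d,\lambda)$-graph $G$ with $d/\lambda\ge C$. Let $H_0$ be a multigraph, possibly with loops, with no isolated vertices and with maximum degree at most $d/5$. If $H$ is an $n$-vertex graph obtained by replacing each edge of $H_0$ with a path of length at least $C\log n/\log(d/\lambda)$, then $G$ contains a copy of $H$.
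\end{theorem}

For example, for some $c>0$, the graph $G$ contains a spanning subdivision of $K_t$ with path lengths differing by at most one whenever $2\le t\le c\min\{d,\sqrt{n\log(d/\lambda)/\log n}\}$. Lee, Pavez-Sign\'e and Petrov~\cite{LPP} obtained such subdivisions for $d/\lambda\ge C\log^3n$ and $t\le c\min\{d,\sqrt{n/\log^3n}\}$.

Both theorems hold in a wider class of graphs. Write $e(X,Y)$ for the number of pairs $(x,y)\in X\times Y$ that form an edge. Given $1\le\lambda\le d\le n$, we call an $n$-vertex graph \emph{$(d,\lambda)$-pseudorandom} if its degrees lie in $[d/2,2d]$ and
\begin{equation}\label{eq:mix}
\Big|e(X,Y)-\frac dn|X||Y|\Big|\le\lambda\sqrt{|X||Y|}\qquad\text{for all vertex sets }X,Y.
\end{equation}
By the expander mixing lemma, every $(n,d,\lambda)$-graph with $1\le\lambda\le d$ is $(d,\lambda)$-pseudorandom. Our main result is the following.

\begin{theorem}\label{thm:main}
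There exists $C>0$ such that the following holds for every $(d,\lambda)$-pseudorandom graph $G$ on $n$ vertices with $d/\lambda\ge C$. Let $T$ be a set of at most $n/3$ vertices such that every vertex of $G$ has at least $d/4$ neighbours outside $T$. Let $a_1,b_1,\dots,a_k,b_k\in T$ be distinct, and let $\ell_1,\dots,\ell_k$ be integers with
\[\ell_i\ge C\,\frac{\log n}{\log(d/\lambda)}\quad\text{for all }i\in[k]\qquad\text{and}\qquad\sum_{i=1}^k(\ell_i-1)=n-|T|.\]
Then there are paths $P_1,\dots,P_k$, where $P_i$ joins $a_i$ to $b_i$ and has length $\ell_i$, whose interiors partition $V(G)\setminus T$.
\end{theorem}

Taking all the $\ell_i$ equal gives spanning linking systems of depth $O(\log n/\log(d/\lambda))$. For $np\ge C\log n$, the graph $G(n,p)$ is typically $(np,O(\sqrt{np}))$-pseudorandom~\cite{FO}, so we recover the results of~\cite{CLZ} on cycle factors and linking systems, up to constant factors. We also obtain a proof of the Krivelevich--Sudakov conjecture that does not use rotations.

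Our starting point is the method by which Ara\'ujo, Moreira and Pavez-Sign\'e~\cite[Section~3]{AMP} embed trees with many leaves in expanders. They reserve a random set for the vertices at which a final matching will be attached. They then build the rest of the tree one leaf at a time, keeping the embedding \emph{good}, and use Hall's theorem to match the reserved vertices into whatever is left. We finish in the same way. However, a matching does not control which vertex is joined to which, and for cycles this matters. Most of our work goes into regaining that control.

The paper is organised as follows. Section~\ref{sec:overview} outlines the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:paths} develops the embedding tools. We construct linking systems in Section~\ref{sec:link} and covers by few short paths in Section~\ref{sec:cover}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and deduce Theorems~\ref{thm:cycles} and~\ref{thm:subdiv} in Section~\ref{sec:deduce}.

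\section{Overview}\label{sec:overview}

Put $g=\log n/\log(d/\lambda)$. Good embeddings allow us to join any two vertices by a path of length $O(g)$ inside a reserved pool. The difficulty is that most of the pool stays unused, and we do not know in advance which part.

\subsection{Covering the leftover} A constant number of perfect matchings, each anchored in reserved random sets, cover any leftover by $\Theta(n)$ paths of bounded length with prescribed sets of endpoints. These are too many paths, since we can afford only $O(n/g)$ connections of length $g$.

We therefore plant in the pool a structure that turns any cover by $N$ paths into a cover by about $N/2$ paths of about twice the length. Suppose that a path ends at $a$ and we wish to continue it from $b$. Instead of walking from $a$ to $b$, we switch along a route from $a$ to $b$ whose edges lie alternately outside and inside a few auxiliary paths. This preserves the set of covered vertices. The routes come from an acyclic superconcentrator, and the auxiliary paths traverse it in topological order, so switching creates neither cycles nor long paths. The structure has $O(N\log^2(n/N))$ vertices, which is summable as $N$ halves. We end up with $O(n/g)$ paths, each on $O(g)$ vertices.

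\subsection{Linking} Next we build a linking system with $W=\Theta(n/g)$ pairs of terminals. Each permutation of $[W]$ can be routed through the pool, and there are far more permutations than subsets of the pool. Hence many permutations are routed through exactly the same vertices. By a product theorem for alternating groups, a bounded number of such stages, suitably wired together, realise every even permutation. One more cycle takes care of parity.

\subsection{Correcting the lengths} The linking system lets us concatenate paths in any order. We combine the paths that cover the leftover with pieces cut in advance from one long path, and a theorem of M.~Hall on abelian groups makes the lengths exact.

\section{Paths in expanders}\label{sec:paths}

In Sections~\ref{sec:paths}--\ref{sec:main}, $G$ and $T$ are as in Theorem~\ref{thm:main}, and $V=V(G)$. We fix a large multiple $K$ of $1000$, and take $C$ sufficiently large in terms of $K$. The constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ are absolute; in particular, they do not depend on $K$. We write $\Gamma(X)=\bigcup_{x\in X}N(x)$, and set
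\[\kappa=\frac d\lambda,\qquad g=\frac{\log n}{\log\kappa},\qquad m=\Big\lceil\frac{2n}\kappa\Big\rceil,\qquad q=\lfloor\sqrt\kappa\rfloor.\]
Note that $n\ge d\ge\kappa\ge C$, so $1\le g\le\log n$ and $m\le3n/\kappa$. By~\eqref{eq:mix},
\begin{equation}\label{eq:joined}
\frac d{2n}|X||Y|\le e(X,Y)\le\frac{3d}{2n}|X||Y|\qquad\text{whenever }|X|,|Y|\ge m.
\end{equation}

\subsection{Reserved sets}

\begin{lemma}\label{lem:split}
Let $2\le r\le K$, and suppose that every vertex of $G$ has at least $a\ge d/4$ neighbours in $U\subseteq V$. Then $U$ contains $r$ disjoint sets of size $\lfloor|U|/r\rfloor$, in each of which every vertex of $G$ has at least $0.9a/r$ neighbours.
\end{lemma}

\begin{proof}
Discard fewer than $r$ vertices, and split the rest of $U$ into $r$-tuples. Distribute each tuple among the $r$ sets by an independent uniformly random bijection. The number of neighbours of a given vertex in a given set is a sum of independent indicators with mean at least $(a-r)/r$. By Chernoff's bound it is less than $0.9a/r$ with probability $e^{-\Omega(d/K)}$. This event is determined by at most $2d$ tuples, and each tuple affects at most $2dr^2$ such events. As $d\ge C$, the Lov\'asz Local Lemma gives the result.
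\end{proof}

Apply Lemma~\ref{lem:split} to $V\setminus T$ with $r=K$, and call the resulting sets \emph{cells}. They have a common size $u\in[n/2K,n/K]$, and every vertex has at least $d/5K$ neighbours in each cell. Let $k_0=K/1000$ and $N_0=4u$. We fix four disjoint unions of cells: the \emph{pool} $R$ and a set $R^*$, made of $k_0$ cells each, and sets $S_0$ and $E_0$, made of four cells each.

\begin{definition}
Let $S,E\subseteq X$ be disjoint sets of equal size. An \emph{$(S,E,\ell)$-cover} of $X$ is a partition of $X$ into $|S|$ paths of $G$, each of which starts in $S$, ends in $E$ and has at most $\ell$ vertices.
\end{definition}

The next lemma is our version of the final matching in~\cite{AMP}. Reserved sets are used in a similar way in~\cite{Mon,CLZ}.

\begin{lemma}\label{lem:base}
Every set $X\supseteq S_0\cup E_0\cup R^*$ with $|X|\le k_0N_0$ has an $(S_0,E_0,k_0+2)$-cover.
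\end{lemma}

\begin{proof}
We first show that there is a perfect matching between any two disjoint sets $Y,Y'$ of equal size that each contain a cell. Otherwise, by Hall's theorem, there are $A\subseteq Y$ and $A'\subseteq Y'$ with $e(A,A')=0$ and $|A|+|A'|>|Y|$. By symmetry and~\eqref{eq:joined}, we may assume that $0<|A|<m$. The set $B=\Gamma(A)\cap Y'$ is smaller than $A$, and so~\eqref{eq:mix} gives the contradiction
\[\frac d{5K}|A|\le e(A,B)\le\Big(\frac{dm}n+\lambda\Big)|A|\le\frac{4d}\kappa|A|.\]

Now partition $X\setminus(S_0\cup E_0)$ into sets $X_1,\dots,X_{k_0}$ of size at most $N_0$, each containing a cell. Start with the $N_0$ one-vertex paths in $S_0$. At step $i$, the set of current endpoints contains a cell. Choose $|X_i|$ endpoints, including that cell, and extend their paths by a perfect matching to $X_i$. After $k_0$ steps, match the $N_0$ endpoints to $E_0$.
\end{proof}

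\subsection{Good embeddings}

We now adapt the good embeddings of~\cite{AMP}. They go back to Friedman and Pippenger~\cite{FP}, Haxell~\cite{Hax}, and Balogh, Csaba and Samotij~\cite{BCS}; for the deletion step see~\cite{FFP,DKN}. Put $D=20q$ and $m_0=\lfloor n/(4\cdot10^4D)\rfloor\ge1$.

An \emph{allocation} is a family of disjoint sets $F_v\subseteq N(v)\cap R$, for $v\in V$, each of size at most $D$. The elements of $F_v$ are the \emph{children} of $v$, and the elements of $F=\bigcup_vF_v$ are \emph{used}. The allocation is \emph{good} if
\[\sigma(X):=|(\Gamma(X)\cap R)\setminus F|-\sum_{v\in X}(D-|F_v|)\ge0\qquad\text{whenever }|X|\le m_0.\]

\begin{lemma}\label{lem:good}
The empty allocation is good, and deleting a child preserves goodness. If a good allocation has $|F|<n/10^5$ and $|F_v|<D$, then $v$ can be given one more child so that it remains good.
\end{lemma}

\begin{proof}
Every vertex has at least $d/5000$ neighbours in $R$. Let $X\neq\emptyset$ and $Y=\Gamma(X)\cap R$. If $|Y|<\min\{4D|X|,n/10^4\}$, then~\eqref{eq:mix} gives
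\[\frac d{5000}|X|\le e(X,Y)\le\Big(\frac d{10^4}+\lambda\sqrt{4D}\Big)|X|,\]
which is false since $\lambda\sqrt{4D}\le9d\kappa^{-3/4}$. Thus $|Y|\ge4D\min\{|X|,m_0\}$, and in particular the empty allocation is good. Deleting a child of $v$ leaves $\sigma(X)$ unchanged if $v\in X$, and does not decrease it otherwise.

For the last assertion, note that $\sigma(X)\ge2Dm_0-|F|>0$ when $m_0\le|X|\le2m_0$. Call $X$ \emph{tight} if $|X|\le m_0$ and $\sigma(X)=0$. Since $\sigma$ is submodular, tight sets $X,X'$ satisfy $\sigma(X\cup X')\le0$, so $X\cup X'$ has size less than $m_0$ and is tight. Hence the union $X^*$ of all tight sets that avoid $v$ is tight, and $|X^*|<m_0$. As $\sigma(X^*\cup\{v\})\ge0$ and $|F_v|<D$, there is an unused vertex $y\in(N(v)\cap R)\setminus\Gamma(X^*)$. Adding $y$ to $F_v$ lowers $\sigma(X)$, by one, only if $v\notin X$ and $y\in\Gamma(X)$. No such set is tight.
\end{proof}

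From now on we maintain one good allocation, initially empty. A vertex is \emph{new} if it is added by the step being described. To get a new vertex with no prescribed neighbour, we give a child to a childless vertex of $R^*$; vertices of $R^*$ receive children for no other purpose. We never give children to unused vertices of $R$, and we delete only childless vertices, so a new vertex starts with no children. Lemma~\ref{lem:good} requires bounds on the number of used vertices and on the number of children. We assume these bounds for now, and check them in Section~\ref{sec:check}.

A \emph{fan of depth $j$} at $v$ is a complete $q$-ary tree of depth $j$ rooted at $v$, with every edge subdivided once. It has at most $4q^j$ vertices besides $v$, and its $q^j$ vertices at distance $2j$ from $v$ are its \emph{tips}. We can grow a fan of new vertices by Lemma~\ref{lem:good}. For $1\le s\le n$, let $j(s)$ be the least $j\ge0$ with $sq^j\ge m$. If $j(s)\ge1$, then $sq^{j(s)}<qm\le3n/\sqrt\kappa$. It follows that
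\begin{equation}\label{eq:depth}
j(s)\le\frac{\log(n/s)}{\log q},
\end{equation}
and that fans of depth $j(s)$ at $40s$ vertices use at most $n/10^6$ new vertices. Put $e_0=4j(1)+4=O(g)$.

\begin{lemma}\label{lem:connect}
\begin{enumerate}[(a)]
\item Given disjoint sets $X,Y$ of size $s$, we can add a path of length $4j(s)+1$ from $X$ to $Y$ whose interior vertices are new.
\item Given vertices $v,v'$, we can add a path of length $e_0$ from $v$ to $v'$ (a cycle if $v=v'$) whose interior vertices are new.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), grow fans of depth $j(s)$ at all vertices of $X\cup Y$. By~\eqref{eq:joined}, some tip on the side of $X$ is adjacent to a tip on the side of $Y$. Keep the two branches leading to these tips, and delete the rest of the fans. For (b), add a new path of length two at $v$ and a new child of $v'$, and join their ends using (a) with $s=1$.
\end{proof}

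\section{Linking systems}\label{sec:link}

The following theorem was conjectured by Liebeck, Nikolov and Shalev~\cite{LNS}, and proved by Gill, Lifshitz, Pyber and Szab\'o~\cite{GLPS} and Lifshitz~\cite{Lif}.

\begin{theorem}\label{thm:LNS}
There is a constant $c$ such that, if $\Pi$ is a subset of a non-abelian finite simple group $\mathcal G$ and $|\Pi|\ge2$, then $\mathcal G$ is a product of at most $c\log|\mathcal G|/\log|\Pi|$ conjugates of $\Pi$.
\end{theorem}

In particular, there is an absolute constant $t$ with the following property. If $W\ge5$ and $\Pi\subseteq\Alt(W)$ has size at least $|\Alt(W)|^{1/2}$, then
\begin{equation}\label{eq:product}
\Alt(W)=\pi_t\Pi\pi_{t-1}\Pi\cdots\pi_1\Pi\pi_0
\end{equation}
for some $\pi_0,\dots,\pi_t\in\Alt(W)$. Set $L=(2t+2)e_0=O(g)$. The idea of placing partial linking systems in series also appears in~\cite{CLZ}, where they come from independent random graphs.

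\begin{prop}\label{prop:link}
Let $n/Kg\le W\le n/10^6L$, and let $v_1,\dots,v_W$ and $v'_1,\dots,v'_W$ be two lists of vertices, neither with repetitions. We can add a set $Y$ of $WL$ new vertices with the following property. For every $\rho\in\Sym(W)$, there is a partition of $Y$ into $W$ paths on $L$ vertices, the $i$th of which starts at a neighbour of $v_i$ and ends at a neighbour of $v'_{\rho(i)}$.
\end{prop}

\begin{proof}
Take new vertices $z_{r,i}$ and $z'_{r,i}$ for $r\in[t]$ and $i\in[W]$. For each $\tau\in\Alt(W)$, consider the following extension of the current allocation. Using Lemma~\ref{lem:connect}(b), join $z_{r,i}$ to $z'_{r,\tau(i)}$ by a path of length $e_0$, for all $r$ and $i$. Let $Y_r(\tau)$ be the set of interior vertices of the $W$ paths with first index $r$.

The sets $Y_1(\tau),\dots,Y_t(\tau)$ are disjoint, so this sequence takes at most $(t+1)^n$ values. On the other hand, since $\log W\ge\frac12\log n$,
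\[\log|\Alt(W)|\ge\frac12W\log W\ge\frac{n\log\kappa}{4K}\ge2n\log(t+1).\]
Hence some sequence $(Y_1,\dots,Y_t)$ arises from a set $\Pi$ of at least $|\Alt(W)|^{1/2}$ permutations. We continue from the good allocation produced by one member of $\Pi$. For each $r\in[t]$ and each $\tau\in\Pi$, the graph $G$ contains paths of length $e_0$ from $z_{r,i}$ to $z'_{r,\tau(i)}$, for $i\in[W]$, whose interiors partition $Y_r$. Choose $\pi_0,\dots,\pi_t$ as in~\eqref{eq:product}.

Next, add a cycle $x_1y_1x_2y_2\dots x_hy_h$ on new vertices, where $h=e_0/2\le W$, and add disjoint edges $x_iy_i$ on new vertices for $h<i\le W$. This gives two perfect matchings between the $x_i$ and the $y_i$. One is the identity. The other is a cyclic permutation of $[h]$, which is odd because $h$ is even.

Finally, for each $i\in[W]$, add paths of length $e_0$ joining
\[v_i\text{ to }z_{1,\pi_0(i)},\qquad z'_{r,i}\text{ to }z_{r+1,\pi_r(i)}\ \ (1\le r<t),\qquad z'_{t,i}\text{ to }x_{\pi_t(i)},\qquad y_i\text{ to }v'_i.\]
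Let $Y$ consist of all vertices added. Any choice of $\tau_1,\dots,\tau_t\in\Pi$ and of one of the two matchings partitions $Y$ into $W$ paths, each on $(2t+2)e_0=L$ vertices. By~\eqref{eq:product}, every permutation $\rho$ arises in this way.
\end{proof}

\section{Covering with few short paths}\label{sec:cover}

This section is devoted to the following strengthening of Lemma~\ref{lem:base}.

\begin{prop}\label{prop:cover}
We can add a set $Y^*$ of at most $n/10^6$ new vertices, and choose disjoint sets $S,E\subseteq S_0\cup E_0\cup Y^*$ of a common size $N\in[N_0/2g,N_0/g]$, so that the following holds. If $X\supseteq S_0\cup E_0\cup R^*$ is disjoint from $Y^*$ and $|X|\le k_0N_0$, then $X\cup Y^*$ has an $(S,E,n/50N)$-cover.
\end{prop}

\subsection{Networks}

\begin{definition}
Let $I$ and $O$ be disjoint sets of vertices. A \emph{network} from $I$ to $O$ is an oriented subgraph of $G$ with no directed cycle, of the following form. Its vertices are those of $I\cup O$ and distinct new vertices $x_1,y_1,\dots,x_r,y_r$. Its edges are the \emph{links} $y_i\to x_i$, for $i\in[r]$, and some \emph{arcs}, each going from $I\cup\{x_1,\dots,x_r\}$ to $O\cup\{y_1,\dots,y_r\}$. A \emph{route} is a directed path from $I$ to $O$.
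\end{definition}

Thus a route alternates between arcs and links, and it begins and ends with an arc.

\begin{lemma}\label{lem:joined}
Let $1\le s\le N_0$, and let $I,O$ be disjoint sets of size at most $20s$. We can add a network from $I$ to $O$ with $O(s\log(n/s))$ links, and define a bipartite graph $H$ between $I$ and $O$, such that
\begin{enumerate}[(a)]
\item $H$ has an edge between any $s$ vertices of $I$ and any $s$ vertices of $O$, and
\item for each matching in $H$, there are disjoint routes joining the matched pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $|I|,|O|\ge s$, as otherwise the network with no edges will do. Grow fans of depth $j=j(s)$ at all vertices of $I\cup O$. Let $\mathcal E$ be the set of edges of $G$ between the tips on the side of $I$ and the tips on the side of $O$. Let $A\subseteq I$ and $B\subseteq O$ have size $s$. By~\eqref{eq:joined}, at least a $1/1200$ proportion of $\mathcal E$ joins tips above $A$ to tips above $B$. Choose $48000s$ edges of $\mathcal E$ independently and uniformly at random. Since $2^{40s}e^{-40s}<1$, some outcome contains such an edge for every pair $(A,B)$. Fix this outcome, and let $H$ join two vertices if a chosen edge joins their fans. Then (a) holds.

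Keep the chosen edges and the branches leading to their ends, and delete the rest of the fans. Orient the branches away from $I$ and towards $O$, and orient the chosen edges from the side of $I$ to the side of $O$. Declare the links to be the edges between depths $2i-1$ and $2i$ of a fan, for $i\in[j]$. This is a network with $O(sj)$ links, and~\eqref{eq:depth} gives the required bound. Property (b) holds because the fans are disjoint.
\end{proof}

We now follow the recursive construction of superconcentrators due to Valiant~\cite{Val} and Pippenger~\cite{Pip}.

\begin{lemma}\label{lem:super}
Let $1\le N\le N_0$, and let $I,O$ be disjoint sets of size at most $N$. We can add a network from $I$ to $O$ with $O(N\log(n/N))$ links in which any $A\subseteq I$ and $B\subseteq O$ of equal size are joined by $|A|$ disjoint routes.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:joined} to $I$ and $O$ with $s=\lceil N/20\rceil$, obtaining a graph $H$. Given $A$ and $B$, a maximal matching in $H[A,B]$ provides disjoint routes for all but fewer than $s$ vertices on each side. If $s=1$ we are done, so assume that $N>20$, in which case $5s\le N/2$.

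Add $4s$ links on new vertices. Apply Lemma~\ref{lem:joined} to $I$ and the set of tails of these links, obtaining a graph $H'$. Let $Z\subseteq I$ be maximal subject to $|Z|\le2s$ and $|\Gamma_{H'}(Z)|\le|Z|$. Any $s$ vertices of $I$ have more than $3s$ neighbours in $H'$, so $|Z|<s$. By maximality, every non-empty $A'\subseteq I\setminus Z$ with $|A'|\le s$ satisfies $|\Gamma_{H'}(A')|>|A'|$. For each $z\in Z$, add a new link whose tail is a child of $z$, together with the arc from $z$ to that tail. Let $I'$ be the set of heads of these $4s+|Z|<5s$ links. By Hall's theorem, every set of at most $s$ vertices of $I$ can be joined to $I'$ by disjoint directed paths.

Symmetrically, construct a set $O'$ of fewer than $5s$ tails of new links, from which every set of at most $s$ vertices of $O$ can be reached by disjoint directed paths. Apply the lemma recursively to $I'$ and $O'$, with $\lfloor N/2\rfloor$ in place of $N$. The union of all these oriented graphs is a network from $I$ to $O$. The vertices of $A$ and $B$ that the maximal matching missed can be joined through $I'$ and $O'$. The number of links is
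\[O\Big(\sum_{i\ge0}2^{-i}N\log(2^in/N)\Big)=O(N\log(n/N)).\qedhere\]
\end{proof}

\subsection{From networks to covers}

The next lemma threads a few auxiliary paths through a network, so that all of its vertices are covered whichever routes we need.

\begin{lemma}\label{lem:thread}
Let $n/\log^2n\le N\le N_0$ and $\xi=\log(n/N)$, and let $I,O$ be disjoint sets of size at most $N$. We can add a set $Y$ of $O(N\xi^2)$ new vertices, containing disjoint sets $S_Y,E_Y$ with $|S_Y|=|E_Y|\le3N/\xi^2$, such that the following holds. For all $A\subseteq I$ and $B\subseteq O$ of equal size, $A\cup B\cup Y$ has an $(A\cup S_Y,B\cup E_Y,O(\xi^4))$-cover.
\end{lemma}

\begin{proof}
Note that $\xi\ge\log(K/4)$ is large. Take the network from Lemma~\ref{lem:super}, with links $y_i\to x_i$ for $i\in[r]$, where $r=O(N\xi)$. As it is acyclic, we may number the links so that every arc $x_i\to y_j$ has $i<j$.

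Put $b=\lceil N/\xi^2\rceil$. Split $[r]$ into $h=O(\xi^3)$ consecutive \emph{blocks} of size $b$, except that the last block may be smaller. (If $r=0$, we take one empty block.) Let $s=\lceil b/h\rceil$. Then $s=\Omega(N/\xi^5)$, so $j(s)=O(\xi)$ by~\eqref{eq:depth}.

Consider two consecutive blocks. Using Lemma~\ref{lem:connect}(a) repeatedly, join vertices $y_i$ of the earlier block to vertices $x_j$ of the later block by disjoint paths of length $O(\xi)$, which we call \emph{connectors}. Since the earlier block is at least as large as the later one, we can continue until fewer than $s$ vertices $x_j$ of the later block have no connector. Do this for every pair of consecutive blocks, and orient each connector from $y_i$ to $x_j$.

Let $Y$ consist of the vertices of the links and connectors, so $|Y|=O(N\xi^2)$. Let $S_Y$ be the set of vertices $x_i$ with no connector, and $E_Y$ the set of vertices $y_i$ with no connector. Then
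\[|E_Y|=|S_Y|\le b+h(s-1)\le2b\le3N/\xi^2.\]

Given $A$ and $B$, take $|A|$ disjoint routes from $A$ to $B$. The arcs on these routes, together with the links not on them, form a perfect matching $M$ between $A\cup\{x_1,\dots,x_r\}$ and $B\cup\{y_1,\dots,y_r\}$. Orient $M$ from the first set to the second; in particular, its links now go from $x_i$ to $y_i$. In the union of $M$ and the connectors, each vertex of $A\cup B\cup Y$ has in-degree one unless it lies in $A\cup S_Y$, and out-degree one unless it lies in $B\cup E_Y$.

An edge $x_i\to y_j$ of $M$ has $i\le j$, and each connector advances to the next block. Hence the union has no directed cycle, and each directed path in it uses fewer than $h$ connectors. It is therefore a cover of the required kind, by paths on $O(h\xi)=O(\xi^4)$ vertices.
\end{proof}

\subsection{Halving the number of paths}

\begin{lemma}\label{lem:halve}
Let $S,E$ be disjoint sets of size $N$, where $n/\log^2n\le N\le N_0$, and let $\xi=\log(n/N)$. We can add a set $Y$ of $O(N\xi^2)$ new vertices, and choose disjoint sets $S',E'\subseteq S\cup Y$ of a common size $N'$, where
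\[\frac N2\le N'\le\Big(1+\frac{14}{\xi^2}\Big)\frac N2,\]
so that the following holds. If a set $X$ disjoint from $Y$ has an $(S,E,\ell)$-cover, then $X\cup Y$ has an $(S',E',2\ell+O(\xi^4))$-cover.
\end{lemma}

\begin{proof}
Partition $S=S^{(1)}\cup S^{(2)}$ with $|S^{(1)}|=\lceil N/2\rceil$, and take a set $O$ of $\lceil N/2\rceil$ new vertices. Apply Lemma~\ref{lem:thread} to the pair $(E,S^{(2)})$ to obtain $Y_1$, and to the pair $(E,O)$ to obtain $Y_2$. Set
\[Y=O\cup Y_1\cup Y_2,\qquad S'=S^{(1)}\cup S_{Y_1}\cup S_{Y_2},\qquad E'=O\cup E_{Y_1}\cup E_{Y_2}.\]
These sets have the stated sizes.

Consider an $(S,E,\ell)$-cover of $X$. Let $A_1\subseteq E$ consist of the ends of $|S^{(2)}|$ paths that start in $S^{(1)}$, and let $A_2=E\setminus A_1$. Then $|A_2|=|O|$. We have the following four families of paths:
\begin{enumerate}[(1)]
\item the paths of the given cover that start in $S^{(1)}$;
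\item the cover of $A_1\cup S^{(2)}\cup Y_1$ from Lemma~\ref{lem:thread};
\item the paths of the given cover that start in $S^{(2)}$;
\item the cover of $A_2\cup O\cup Y_2$ from Lemma~\ref{lem:thread}.
\end{enumerate}
They meet only at the vertices of $E\cup S^{(2)}$. At each such vertex one path ends and a path of a later family starts. Their union is therefore a partition of $X\cup Y$ into paths from $S'$ to $E'$, each made of at most one path from each family.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Starting from $(S_0,E_0)$, apply Lemma~\ref{lem:halve} repeatedly to obtain pairs $(S_j,E_j)$ of sets of size $N_j$. Stop at the first index $J$ with $N_J\le N_0/g$. The lemma applies at each step, since $N_0/g\ge n/\log^2n$. Let $(S,E)=(S_J,E_J)$ and $N=N_J\ge N_0/2g$, and let $Y^*$ consist of all vertices added.

Write $\xi_j=\log(n/N_j)$. Then $\log(K/4)\le\xi_0\le\log K$. As $N_j/2\le N_{j+1}\le0.6N_j$, we have $\xi_0+j/2\le\xi_j\le\xi_0+j$. Since $K$ is large, it follows that
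\[N_j\le2^{-j}N_0\prod_{i<j}\Big(1+\frac{14}{\xi_i^2}\Big)\le2^{1-j}N_0.\]
Hence $|Y^*|=O\big(\sum_jN_j\xi_j^2\big)=O(n\log^2K/K)\le n/10^6$.

Let $X$ be as in the statement. Lemma~\ref{lem:base}, followed by the conclusion of Lemma~\ref{lem:halve} for each step in turn, gives an $(S,E,\ell)$-cover of $X\cup Y^*$ with
\[\ell\le2^J\Big(k_0+2+O\Big(\sum_{j<J}2^{-j}\xi_j^4\Big)\Big)=2^J\big(k_0+O(\log^4K)\big).\]
Therefore $N\ell\le\frac{8n}K\big(\frac K{1000}+O(\log^4K)\big)\le n/50$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Correcting the lengths}

We need the following theorem of M.~Hall~\cite{Hall}.

\begin{theorem}\label{thm:hall}
Let $z_1,\dots,z_w$ be elements, not necessarily distinct, of an abelian group of order $w$, and suppose that their sum is zero. Then there are two enumerations $(g_i)$ and $(g_i')$ of the group such that $z_i=g_i-g_i'$ for all $i\in[w]$.
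\end{theorem}

\begin{lemma}\label{lem:lengths}
Suppose that $\ell+1$ divides $w$, and let $n_1,\dots,n_w\in\{0,\dots,\ell\}$ have sum $(w-w^*)(\ell+1)$, where $w^*$ is an integer. Then there are sequences $(\alpha_i)$, $(\beta_i)$ and $(\gamma_i)$ with
\[n_i+\alpha_i+\beta_i+\gamma_i=2\ell+1\qquad\text{for all }i\in[w],\]
such that each of $(\alpha_i)$ and $(\beta_i)$ takes every value in $\{0,\dots,\ell\}$ exactly $w/(\ell+1)$ times, while $(\gamma_i)$ takes the value $\ell+1$ exactly $w^*$ times and is zero otherwise.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:hall} to the elements $(\ell-n_i,0)$ of $\mathbb Z_{\ell+1}\times\mathbb Z_{w/(\ell+1)}$. The first coordinates of $g_i$ and $-g_i'$ give sequences $(\alpha_i)$ and $(\beta_i)$ with the required multiplicities, such that $n_i+\alpha_i+\beta_i\equiv\ell\pmod{\ell+1}$. This sum lies in $[0,3\ell]$, so it equals $\ell$ or $2\ell+1$. Define $\gamma_i\in\{0,\ell+1\}$ accordingly. Since $\sum_i(\alpha_i+\beta_i)=w\ell$, summing over $i$ gives $\sum_i\gamma_i=w^*(\ell+1)$.
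\end{proof}

The point is that the three multisets in this lemma depend on the $n_i$ only through their sum.

\subsection{The embedding}

Apply Proposition~\ref{prop:cover} to obtain $Y^*$, $S$, $E$ and $N$, and note that $n/Kg\le N\le4n/Kg$. Let $\ell=\lceil n/50N\rceil\le Kg$, and let $w$ be the least multiple of $\ell+1$ with $w\ge N$. Then
\[w=O(n/Kg)\qquad\text{and}\qquad n/50\le w\ell\le n/45.\]
Choose a multiple $\Sigma$ of $\ell+1$ in $[3k_0u,4k_0u]$, and put $w^*=w-\Sigma/(\ell+1)$. As $\Sigma\le n/250$, we have $w^*\ge0$. The paths that cover the leftover will have $\Sigma$ vertices in total.

\medskip\noindent\textbf{Step 1 (Planning).} Let $z=2\ell+4+4L$, where $L$ is as in Section~\ref{sec:link}. Then $wz\le n/20$ and $z=O(Kg)$, so $\ell_i\ge4z$ for every $i\in[k]$. It follows that
\[\sum_{i=1}^k\Big\lfloor\frac{\ell_i}{2z}\Big\rfloor\ge\frac{n-|T|}{4z}\ge w.\]
Choose integers $0\le w_i\le\ell_i/2z$ with sum $w$, and put $f_i=\ell_i-1-w_iz-2L\ge1$. Let $W=4w+2k$. Since $k\le2n/Cg$, we have $n/Kg\le W\le n/10^6L$. Summing the definition of $f_i$ gives
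\begin{equation}\label{eq:count}
n-|T|=w(2\ell+4)+WL+\sum_{i=1}^kf_i.
\end{equation}

\medskip\noindent\textbf{Step 2 (Cutting a long path).} Let $U=V\setminus(T\cup R\cup R^*\cup S_0\cup E_0)$. Run a depth-first search in $G[U]$, as in~\cite{BKS}, until there are equally many finished and unvisited vertices. These two sets have no edge between them, so by~\eqref{eq:joined} each has size less than $m$. The remaining vertices form a path, and since $2m\le u$, it has at least $n-|T|-(2k_0+9)u$ vertices. From it we cut the following disjoint subpaths, called \emph{pieces}:
\begin{enumerate}[(i)]
\item $w-N$ single vertices;
\item for each $\alpha\in\{0,\dots,\ell\}$, exactly $2w/(\ell+1)$ paths on $\alpha+1$ vertices;
\item $w^*$ paths on $\ell+2$ vertices, and $w-w^*$ single vertices;
\item for each $i\in[k]$, one path on $f_i$ vertices.
\end{enumerate}
The pieces of types (ii) and (iii) have $w(2\ell+4)-\Sigma$ vertices in total. By~\eqref{eq:count}, the total number of vertices in all pieces is
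\begin{equation}\label{eq:pieces}
n-|T|-WL-\Sigma+(w-N).
\end{equation}
The long path is long enough, because $\Sigma-(w-N)\ge3k_0u-\ell\ge(2k_0+9)u$.

\medskip\noindent\textbf{Step 3 (Linking).} Orient each piece. Let the first list consist of $a_1,\dots,a_k$, the vertices of $E$, and the last vertices of the pieces. Let the second list consist of $b_1,\dots,b_k$, the vertices of $S$, and the first vertices of the pieces. Each list has $W$ entries. Apply Proposition~\ref{prop:link} to these lists, obtaining a set $Y$ of $WL$ vertices.

\medskip\noindent\textbf{Step 4 (Covering the leftover).} Let $X$ be the set of vertices that lie neither in $T\cup Y^*\cup Y$ nor in a piece. Then $X\supseteq S_0\cup E_0\cup R^*$, and by~\eqref{eq:pieces},
\[|X|+|Y^*|+(w-N)=\Sigma\le k_0N_0.\]
By Proposition~\ref{prop:cover}, the set $X\cup Y^*$ has an $(S,E,\ell)$-cover. Adding the pieces of type (i), we obtain $w$ paths, each on at most $\ell$ vertices, with $\Sigma=(w-w^*)(\ell+1)$ vertices in total.

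By Lemma~\ref{lem:lengths}, we can group each of these paths with two pieces of type (ii) and one of type (iii), using every such piece once, so that every group has exactly $2\ell+4$ vertices. Assign $w_i$ groups to each $i\in[k]$. Form a sequence that starts with $a_i$, continues with the $4w_i$ paths in these groups and the $i$th piece of type (iv), and ends with $b_i$.

Pair the last vertex of each term with the first vertex of the next term. Over all $i$, this defines a bijection between the two lists of Step~3. Proposition~\ref{prop:link} realises it by paths that partition $Y$. We thus obtain paths $P_1,\dots,P_k$ whose interiors partition $V\setminus T$, where $P_i$ joins $a_i$ to $b_i$ and has
\[w_i(2\ell+4)+f_i+(4w_i+2)L=\ell_i-1\]
interior vertices.

\subsection{The hypotheses of Lemma~\ref{lem:good}}\label{sec:check}

It remains to check the two bounds that we have assumed. At any time, every used vertex belongs to $Y^*$, to $Y$, or to the fans of a single application of Lemma~\ref{lem:connect} or Lemma~\ref{lem:joined}. Each of these three sets has at most $n/10^6$ vertices, so fewer than $n/10^5$ vertices are used.

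A vertex belongs to $I\cup O$ in at most three calls to Lemma~\ref{lem:super}, counting recursive calls. This happens at most once in the halving step that creates the vertex, and at most twice in the step that removes it from $S_j\cup E_j$. Each call gives it at most $2q+1$ children. In addition, it receives at most $q$ children in the fan that creates it, and at most $q$ as an end of one of the $4s$ links in the proof of Lemma~\ref{lem:super}. Other links, and paths that we keep, account for at most five more, and at any time at most $q$ further children belong to a fan that is about to be pruned. The total is at most $9q+8<D$. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Proofs of Theorems~\ref{thm:cycles} and~\ref{thm:subdiv}}\label{sec:deduce}

\begin{proof}[Proof of Theorem~\ref{thm:subdiv}]
Let $C_0$ be the constant from Theorem~\ref{thm:main}, which we may assume to be large, and take $C=C_0+2$. Every graph with an edge has an eigenvalue at most $-1$, so $\lambda\ge1$ and $G$ is $(d,\lambda)$-pseudorandom. We use no other property of $G$.

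Let $k=e(H_0)$, so $k\le n/C_0$. The branch vertices of $H$ and their neighbours form disjoint stars in $H$, each with at most $d/5$ leaves. These stars have at most $4k\le n/20$ vertices in total.

Apply Lemma~\ref{lem:split} to $V(G)$ with $r=3$ and $a=d/2$, and let $U$ be one of the three sets obtained. Every vertex has at least $0.3d$ neighbours outside $U$. By~\eqref{eq:mix}, any set of at least $n/4$ vertices induces a graph of average degree at least $d/4-\lambda\ge d/5$. We can therefore embed the stars greedily and disjointly in $U$. Let $T\subseteq U$ be the set of vertices they occupy.

The rest of $H$ consists of $k$ paths whose ends are distinct leaves of the stars. Each has length at least $C_0\log n/\log(d/\lambda)$, and together they have $n-|T|$ interior vertices. Theorem~\ref{thm:main} completes the embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
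Apply Theorem~\ref{thm:subdiv} to the multigraph $H_0$ that has one vertex and one loop for each cycle.
\end{proof}

\end{document}
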